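\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\emp}{\mathfrak{n}}
\newcommand{\asat}{\alpha_{\mathrm{sat}}}
\newcommand{\dkl}{\mathcal{D}_{\mathrm{KL}}}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\pg}{\succcurlyeq}

\title{Solving spatially coupled random NAE-SAT up to the satisfiability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Many random constraint satisfaction problems have solutions at densities far beyond the reach of known efficient algorithms. We show that this gap closes when the constraints are spatially coupled, that is, arranged along a long cycle with a finite range of interaction. For random regular $k$-\textsc{nae-sat} with $k$ large, we give a linear-time algorithm that satisfies all but an arbitrarily small fraction of the clauses of a coupled instance. It works at every density below the satisfiability threshold of the uncoupled model, including the condensation regime. Above that threshold no such assignment exists. The result follows from a general theorem: any locally defined structure whose first moment is attained on random regular instances can be found, up to small errors, in linear time on coupled instances.
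\end{abstract}
\maketitle

\section{Introduction}

A \textbf{random constraint satisfaction problem} (\textsc{csp}) imposes a linear number of random constraints on $n$ variables. Two questions are basic: up to what density of constraints does a solution exist, and up to what density can one be found?

The first question is now well understood in several models. For random regular \textsc{nae-sat} with large clause size, the satisfiability threshold was located in \cite{DSS}, the solutions were counted in \cite{SSZ}, and their condensation was established in \cite{NSS}. More recently the existence of the $k$-\textsc{sat} threshold has been proved for all $k$ \cite{Car}, as has the M\'ezard--Parisi formula \cite{OAI,Pan}. None of these results finds a solution. For large $k$, known efficient algorithms stop at a fraction of order $(\log k)/k$ of the threshold \cite{CO}, and broad classes of algorithms provably fail not far beyond that point \cite{GS,BH}. In this paper we show that the whole gap disappears after a change in the global geometry of the instance, one which preserves both its local structure and its threshold.

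\subsection{Main result}

An instance of $d$-regular $k$-\textsc{nae-sat} is a bipartite multigraph in which variables have degree $d$, clauses have degree $k$, and each edge carries a literal in $\{0,1\}$. An assignment satisfies a clause if the $k$ incident values, each added modulo two to its literal, are not all equal. The random instance $\G_n$ has $n$ variables and $\alpha n$ clauses, where $\alpha\equiv d/k$. Its half-edges are matched uniformly at random, and its literals are independent and uniform. For $k$ at least an absolute constant $k_0$, this model has an explicit satisfiability threshold $\asat=2^{k-1}\log2-O(1)$ \cite{DSS}.

The \textbf{spatially coupled instance} $\G_{n,L,w}$ has $n$ variables and $\alpha n$ clauses at each position of the cycle $\Z/L\Z$. Here $1\le w\le L$, and $nd$ is divisible by $k$ and $w$. Its edges form a uniformly random matching of half-edges subject to one condition: for every position $i$ and every $0\le p<w$, exactly $nd/w$ edges join variables at position $i$ to clauses at position $i+p$. The literals are as before. We keep $L$ and $w$ fixed as $n\to\infty$. Thus $\G_{n,L,w}$ is $(d,k)$-regular and has the same local limit as $\G_n$.

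\begin{mainthm}\label{t:main}
Consider $d$-regular $k$-\textsc{nae-sat} with $k\ge k_0$.
\begin{enumerate}[a.]
\item If $\alpha<\asat$, then for every $\epsilon>0$ there exists $w_0$ such that the following holds for all $w\ge w_0$ and $L\ge w^2$. There is a randomized algorithm, using $O(n)$ arithmetic operations, which with high probability finds an assignment violating at most an $\epsilon$ fraction of the clauses of $\G_{n,L,w}$.
\item If $\alpha>\asat$, then there exists $\epsilon>0$ such that for all $L\ge w\ge1$, with high probability every assignment violates more than an $\epsilon$ fraction of the clauses of $\G_{n,L,w}$.
\end{enumerate}
\end{mainthm}

\begin{rmk}
We record what is and is not claimed.
\begin{enumerate}[--]
\item The algorithm is given the positions. The constant in its running time depends on $k,d,\epsilon,w,L$, and we give no bound on it or on $w_0$.
\item The output may violate an $\epsilon$ fraction of the clauses. We do not prove that an exact solution can be found. Part (b) shows that $\asat$ is the exact threshold for this approximate problem.
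\item No algorithm for the uncoupled instance $\G_n$ follows.
\end{enumerate}
\end{rmk}

Spatial coupling comes from coding theory, where it lets belief propagation decode up to the threshold of the optimal decoder \cite{KRU,KYMP}. Hassani, Macris and Urbanke \cite{HMU} brought it to random \textsc{csp}s. They showed by interpolation that it preserves the threshold in several models, and they used the cavity method to predict its effect on the solution space. Achlioptas, Hassani, Macris and Urbanke \cite{AHMU} analyzed simple algorithms on coupled formulas. These do better than on uncoupled formulas, but remain far below the threshold for large $k$. Aref, Macris and Vuffray \cite{AMV} gave numerical and cavity evidence of a similar gain in lossy compression. To our knowledge, Theorem~\ref{t:main} is the first result in which an efficient algorithm reaches the threshold of a \textsc{csp} with a condensation regime.

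\subsection{Statistical physics predictions}

In the picture of \cite{KMRSZ}, the solutions of $\G_n$ break into exponentially many clusters at a density $\alpha_{\mathrm{clust}}$. From a larger density $\alpha_{\mathrm{cond}}<\asat$ onward, a few clusters carry most of the solutions. The first transition is identified with reconstruction on a tree: the values at a distant boundary begin to carry information about the root. This obstructs algorithms based on local resampling.

The prediction of \cite{HMU} is that coupling moves $\alpha_{\mathrm{clust}}$ up to $\alpha_{\mathrm{cond}}$, and that an analogous effect for survey propagation extends to $\asat$. The mechanism is a wave. At the free end of a coupled chain, the boundary carries no information. This state should invade the whole chain whenever it is thermodynamically dominant in the uncoupled model. We prove a general form of this statement (Proposition~\ref{p:saturation}) and turn it into an algorithm. To pass $\alpha_{\mathrm{cond}}$, we apply it to the encoding of clusters from \cite{SSZ} in place of the solutions themselves.

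\subsection{Tight specifications}

We now allow any $d,k\ge2$, and refer to variables and clauses together as \textbf{nodes}. Fix a finite set $\mathcal{M}$ of \textbf{marks}, which are part of the input (literals, for example). Fix also a finite set $\cA$ of \textbf{colors}, which are to be found.

\begin{dfn}[specifications]
A \textbf{specification} is a pair $P=(\dot P,\hat P)$ of permutation-invariant probability measures on $(\mathcal{M}\times\cA)^d$ and $(\mathcal{M}\times\cA)^k$. We require that the color of a single coordinate has the same law $\pi$ under both, and that $\pi$ has full support.

In $\G_n$ or $\G_{n,L,w}$, each variable independently receives marks on its half-edges according to the marginal of $\dot P$, and each clause according to that of $\hat P$. A \textbf{coloring} gives each edge a color. Its \textbf{profile} is the pair of empirical distributions of the marks and colors seen at variables and at clauses.
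\end{dfn}

Let $Z_\delta(\G_n)$ count the colorings whose profile is within $\delta$ of $P$ in the $\ell^1$ norm. As $\delta\downarrow0$, the exponential growth rate of $\E Z_\delta$ tends to the Bethe entropy
\[
\Sigma(P)\equiv\mathcal{H}_{\dot P}(\text{colors}\,|\,\text{marks})
+\alpha\,\mathcal{H}_{\hat P}(\text{colors}\,|\,\text{marks})-d\,\mathcal{H}(\pi).
\]

\begin{dfn}[tightness]
The specification $P$ is \textbf{tight} if for every $\delta>0$ there are infinitely many $n$ with
\[
\P\big(Z_\delta(\G_n)\ge e^{n(\Sigma(P)-\delta)}\big)\ge e^{-\delta n}.
\]
\end{dfn}

Tightness concerns only the uncoupled model, and it is what a successful second moment calculation provides. Our general result makes such calculations algorithmic after coupling.

\begin{mainthm}\label{t:general}
Let $P$ be tight. For every $\epsilon>0$ there exists $w_0$ such that the following holds for all $w\ge w_0$ and $L\ge w^2$. There is a randomized algorithm, using $O(n)$ arithmetic operations, which with high probability finds a coloring of $\G_{n,L,w}$ with profile within $\epsilon$ of $P$.
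\end{mainthm}

When $k=2$, the clauses are the edges of a $d$-regular multigraph on the variables.

\begin{cor}\label{c:col}
Let $q,d\ge3$ with $d<2(q-1)\log(q-1)$, and let $\epsilon>0$. For $w$ large and $L\ge w^2$, a linear-time algorithm $q$-colors the vertices of the coupled $d$-regular graph so that, with high probability, at most an $\epsilon$ fraction of the edges are monochromatic.
\end{cor}

In particular one finds independent sets of density $(2-o_d(1))(\log d)/d$ in the coupled graph. This is twice what local algorithms achieve on random regular graphs \cite{RV}.

\subsection{Proof approach}

The algorithm reads the edges of the input one at a time. It maintains an auxiliary colored graph which has exactly the planted distribution. At each step it first adds a planted edge, and then tries to exchange that edge for the input edge by a Metropolis move that recolors a bounded neighborhood. The move preserves the planted law, so errors do not accumulate. It usually succeeds if a tree recursion, started from full information, converges to a nearly trivial limit. Edge-by-edge insertion with local repair was used for sampling by Efthymiou \cite{Eft}, and Galanis and Zhang \cite{GZ} recently showed how to sample colorings down to non-reconstruction.

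The main task is to deduce the behavior of the coupled recursion from tightness. Proofs of threshold saturation in coding theory analyze fixed points and potential functions \cite{KRU,KYMP}. For a general specification we have no control of these. Instead we obtain a barrier for the recursion from the true posterior of a finite planted system.

Tightness implies that the uncoupled planted graph has small relative entropy with respect to a uniform graph, as in the planting method of \cite{AC}. We transfer this bound to a coupled cycle by interpolation. Earlier comparisons of this kind \cite{HMU,GMU} rely on convexity; we use rotation invariance and concentration instead. We then reveal all colors on a short arc of the cycle. The resulting posterior is fully informative on the arc and nearly trivial somewhere else. It is a supersolution of the recursion, and we slide it along the chain. The concentration step uses the pinning lemma of \cite{Mon,CKPZ}, and is close in spirit to \cite{BP}.

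\subsection{Open problems}

It would be good to remove the remaining $\epsilon$ fraction of violated clauses, and to bound $w_0$. Theorem~\ref{t:main} requires large $k$ only because we quote results proved for large $k$. Part (a) extends to any degrees at which a tight specification encodes solutions, and we do not know whether one exists throughout the satisfiable regime when $k$ is small. Finally, our proofs should adapt to Poisson degrees, but we have not carried this out.

\section{Combinatorial model}\label{s:model}

Fix a specification $P$ and a small $\rho>0$. Let $P^\rho$ be obtained from $P$ by independently replacing each color, with probability $\rho$, by a fresh sample from $\pi$. The single-color marginal is still $\pi$. Given the marks, every vector of colors at a node now has probability at least $(\rho\min\pi)^{\max\{d,k\}}$. Write
\[
N\equiv nd,\qquad \psi(c,c')\equiv\frac{\mathbf{1}\{c=c'\}}{\pi(c)}.
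\]

\subsection{Planted configurations}

A \textbf{class} is a set of $n$ variables or of $\alpha n$ clauses, so each class has $N$ half-edges. Fix a finite collection of classes. For each variable class $u$ and clause class $u'$, prescribe a number $m_{uu'}$ of edges of \textbf{type} $(u,u')$. We require that at most $(1-\rho/2)N$ half-edges are used in each class. Unused half-edges are called \textbf{free}.

In the \textbf{planted configuration}, each node first draws the marks and colors of its half-edges independently from $P^\rho$. The edges are then added one at a time by the \textbf{planted rule}. An edge of type $(u,u')$ draws a color $c\sim\pi$, and joins a uniformly random free half-edge of color $c$ in $u$ to one in $u'$.

The procedure fails if some edge finds no such half-edge. This has probability $e^{-\Omega(n)}$, and we condition on success. Apart from Lemmas~\ref{l:conc} and~\ref{l:quiet}, where we account for it, the conditioning only contributes exponentially small errors and will be ignored.

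Let $a=(a_h)$ be the colors of the half-edges, and $H$ the list of edges. Class $u$ has $N_{u,c}$ half-edges of color $c$, of which $F_{u,c}$ are free; put $F_u\equiv\sum_cF_{u,c}$. If $a$ agrees along every edge, the probability of the configuration given the marks is
\begin{equation}\label{e:Q}
Q(a,H)=\prod_vP^\rho(a_v\,|\,\text{marks})\prod_{e\in H}\pi(a_e)\prod_{u,c}\frac{F_{u,c}!}{N_{u,c}!}.
\end{equation}
In particular the order of insertion is irrelevant. A uniformly random list with the same types has probability $U(H)=\prod_uF_u!/N!$. Define
\[
W_0(a,H)\equiv\prod_vP^\rho(a_v\,|\,\text{marks})\prod_{(h,h')\in H}\psi(a_h,a_{h'}).
\]
Let $\pi_u$ and $\pi_u^{\mathrm{fr}}$ be the empirical color distributions of all half-edges and of the free half-edges in $u$. Stirling's formula gives
\begin{equation}\label{e:ratio}
\frac{Q(a,H)}{U(H)}=n^{O(1)}\,W_0(a,H)
\exp\Big\{\sum_u\Big[F_u\dkl(\pi_u^{\mathrm{fr}}|\pi)-N\dkl(\pi_u|\pi)\Big]\Big\}.
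\end{equation}

Call a configuration \textbf{balanced} if every $N_{u,c}$ is within $n^{2/3}$ of $\pi(c)N$ and every $F_{u,c}$ is within $n^{2/3}$ of $\pi(c)F_u$. This fails with probability $\exp\{-n^{\Omega(1)}\}$. The \textbf{distance} between two configurations is the number of nodes whose data differ, plus the size of the symmetric difference of the edge sets. Two facts are immediate from the planted rule and \eqref{e:Q}.
\begin{enumerate}[(P1)]
\item In a balanced configuration, the planted rule chooses a given free pair $(h,h')$ of type $(u,u')$ with probability $(1+o(1))\psi(a_h,a_{h'})/(F_uF_{u'})$.
\item Suppose two configurations have the same marks and edge counts, lie at bounded distance, and one is balanced. Then the ratio of their $Q$-probabilities is $1+o(1)$ times the ratio of their weights $W_0$.
\end{enumerate}

In the next lemma, the data of a node may include independent auxiliary labels on its half-edges.

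\begin{lem}\label{l:conc}
Let $\Phi$ be a $1$-Lipschitz function of configurations, with any number of edges. For $0<x\le1$ and $n$ large,
\[
\P(|\Phi-\E\Phi|\ge xn)\le Ce^{-cx^2n},
\]
where $C,c>0$ depend only on $d$, $k$ and the number of classes. The same holds if the edge counts are independent Poisson variables with total mean at most $(1-\rho)N$ at each class.
\end{lem}

\begin{proof}
Sample the node data and the edge colors independently. For each $u$ and $c$, take a uniformly random maximum matching between the edge ends of color $c$ at $u$ and the half-edges of color $c$ in $u$. Discard any edge with an unmatched end. When nothing is discarded this is the planted configuration.

Expose the node data, the edge colors and the matchings, one item at a time. If one element is added to either side, the two uniform maximum matchings can be coupled to differ in a bounded number of pairs. Two outcomes of a step in the exposure of a matching are coupled by a transposition. Hence the Doob martingale of $\Phi$ has $O(n)$ bounded increments, and the Azuma--Hoeffding inequality applies.

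The same coupling shows that the mean of $\Phi$ is Lipschitz in the edge counts, which handles the Poisson case. Conditioning on success changes the mean by $o(1)$, and increases probabilities by a factor at most $1+o(1)$.
\end{proof}

\subsection{Tree recursions}

Let $\mathscr{P}$ be the space of laws $\nu$ of a random probability vector $\mu$ on $\cA$ with mean $\pi$. It is compact in the weak topology. We regard $\nu$ as an experiment: if the hidden color is $c$, one observes $\mu$ with law $\mu(c)\nu(d\mu)/\pi(c)$, and the posterior of the color is then $\mu$.

Write $\nu\pl\nu'$ if $\int g\,d\nu\le\int g\,d\nu'$ for all continuous convex $g$. This order is closed under weak limits and preserved by mixtures, and monotone sequences converge. Its least element is $\bot\equiv\delta_\pi$. Its greatest element $\top$ is the experiment that reveals the color.

For $\omega\in\mathscr{P}$, let $\dot\Gamma(\omega)$ be the law of the posterior of the first color under $\dot P^\rho$, given all the marks and independent runs of $\omega$ on the other $d-1$ colors. Explicitly,
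\[
\int g\,d\dot\Gamma(\omega)=\sum_{\mathfrak m\in\mathcal{M}^d}\int\|z\|_1\,g\Big(\frac z{\|z\|_1}\Big)\prod_{i=2}^d\omega(d\mu_i),
\qquad
z(c)\equiv\sum_{a:\,a_1=c}\dot P^\rho(\mathfrak m,a)\prod_{i=2}^d\frac{\mu_i(a_i)}{\pi(a_i)}.
\]
Define $\hat\Gamma$ in the same way from $\hat P^\rho$. The integrand is continuous, and it is convex in each $\mu_i$ when $g$ is convex. Hence $\dot\Gamma$ and $\hat\Gamma$ are continuous and monotone maps of $\mathscr{P}$.

Finally, let $\varphi(x)\equiv x\log x-x+1\ge0$, and put
\[
\langle\mu,\mu'\rangle\equiv\sum_c\frac{\mu(c)\mu'(c)}{\pi(c)},\qquad
K(\nu,\nu')\equiv\iint\varphi(\langle\mu,\mu'\rangle)\,\nu(d\mu)\,\nu'(d\mu').
\]
The function $K$ is continuous, and nondecreasing in each argument. For $\nu,\nu'\in\mathscr{P}$, the function $\langle\mu,\mu'\rangle$ is a probability density with respect to $\nu\otimes\nu'$. So Pinsker's inequality gives
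\begin{equation}\label{e:pinsker}
\iint|\langle\mu,\mu'\rangle-1|\,\nu(d\mu)\,\nu'(d\mu')\le\sqrt{2K(\nu,\nu')}.
\end{equation}

\section{Proof outline}

\subsection{The coupled recursion}

Fix $0<\eta<1/4$ and let $t_\star\equiv1-2\eta$. We cut the cycle open, and use only a fraction $t_\star$ of the edges. The corresponding tree recursion is defined as follows. For $i\notin[0,L)$, set $\dot\xi^r_i=\hat\xi^r_i=\bot$ for all $r$. For $i\in[0,L)$, set $\dot\xi^0_i=\hat\xi^0_i=\top$ and
\begin{equation}\label{e:rec}
\dot\xi^{r+1}_i=\dot\Gamma\Big(\frac{t_\star}w\sum_{p=0}^{w-1}\hat\xi^r_{i+p}+(1-t_\star)\bot\Big),\qquad
\hat\xi^{r+1}_i=\hat\Gamma\Big(\frac{t_\star}w\sum_{p=0}^{w-1}\dot\xi^r_{i-p}+(1-t_\star)\bot\Big).
\end{equation}
Thus $\dot\xi^r_i$ describes what the colors at distance $r$ reveal about a free half-edge of a variable at position $i$. The condition we need is
\begin{equation}\label{e:small}
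K(\dot\xi^r_i,\hat\xi^r_j)\le\eta^2\quad\text{for all }i,j\in[0,L).
\end{equation}

\begin{ppn}[proved in Section~\ref{s:alg}]\label{p:alg}
Suppose $\rho\le\eta$ and \eqref{e:small} holds for some $r\ge1$. There is a randomized algorithm, using $O(n)$ arithmetic operations, which colors the half-edges of $\G_{n,L,w}$. With high probability the profile is within $o(1)$ of $P^\rho$, and the two halves of an edge differ in color for at most a $7\eta+w/L$ fraction of the edges.
\end{ppn}

\begin{ppn}[proved in Section~\ref{s:sat}]\label{p:saturation}
Let $P$ be tight. For every $\eta\in(0,1/4)$ there exist $\rho\in(0,\eta]$ and $w_0$ such that, for all $w\ge w_0$ and all $L$, condition \eqref{e:small} holds for $r$ large enough.
\end{ppn}

\subsection{Conclusion of main results}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Take $w\ge\max\{w_0,1/\eta\}$ and $L\ge w^2$, and apply the two propositions. Give each edge the color of its half at the variable. The resulting profile is within $O_{d,k}(\eta)$ of $P$, so it suffices to take $\eta$ small.
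\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}a]
We regard the literals as marks on the clause half-edges. Let $\alpha_{\mathrm{lbd}}\equiv(2^{k-1}-2)\log2$.

\smallskip\noindent\emph{The case $\alpha\le\alpha_{\mathrm{lbd}}$.}
Take $\cA=\{0,1\}$. Under $\dot P$, all colors equal one uniform bit. Under $\hat P$, the literals are uniform and the colors are uniform among the satisfying vectors. Then $\Sigma(P)=\log2+\alpha\log(1-2^{1-k})$, and the number $Z$ of solutions of $\G_n$ has mean $e^{n\Sigma(P)}$.

By \cite[Prop.~1.1]{DSS} we have $\E Z^2=O((\E Z)^2)$, so $Z\ge\E Z/2$ with probability bounded away from zero. Under the size-biased law, the assignment and the matching are uniform and the literals are independent given these. Hence solutions with profile farther than $\delta$ from $P$ make an exponentially small contribution to $\E Z$. It follows that $P$ is tight, and Theorem~\ref{t:general} gives the claim.

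\smallskip\noindent\emph{The case $\alpha_{\mathrm{lbd}}<\alpha<\asat$.}
We use the $T$-colorings of \cite[Defns.~2.11 and~2.14]{SSZ}, with $\lambda=0$. These are edge colorings from a finite alphabet, subject to a validity condition at each node. For $T$ large, \cite{SSZ} provides a permutation-invariant triple $H_\star=(\dot H,\hat H,\bar H)$ of variable, clause and edge distributions with the following properties. Let $\hat v(\sigma)$ be the fraction of literal vectors for which the clause pattern $\sigma$ is valid, and let
\[
\Sigma_\star\equiv\mathcal{H}(\dot H)+\alpha\mathcal{H}(\hat H)-d\mathcal{H}(\bar H)+\alpha\sum_\sigma\hat H(\sigma)\log\hat v(\sigma).
\]
\begin{enumerate}[(i)]
\item If $\sigma\sim\hat H$ and the literals are uniform among those valid for $\sigma$, then the literals are uniformly distributed \cite[Lem.~3.9 and the discussion after it]{SSZ}.
\item For $T$ large, $\Sigma_\star>0$ \cite[Props.~1.4 and~3.13]{SSZ}.
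\item The expected number of $T$-colorings of $\G_n$ is $O(e^{n\Sigma_\star})$. With probability bounded away from zero, $\Omega(e^{n\Sigma_\star})$ of them have empirical measure within $n^{-1/3}$ of $H_\star$ \cite[Cor.~3.5, Prop.~3.7, Cor.~3.12, with the correction of 2023]{SSZ}.
\end{enumerate}

Let $\dot P=\dot H$, and let $\hat P$ be the joint law in (i). Then $\Sigma(P)=\Sigma_\star$. Conditional on a given coloring being valid, the literal vectors are independent and uniform among the valid ones. So among the colorings near $H_\star$, those with profile farther than $\delta$ from $P$ have expected number at most $e^{n\Sigma_\star-\Omega(n)}$. By (iii), $P$ is tight.

Theorem~\ref{t:general} now gives a coloring which is valid at all but an arbitrarily small fraction of the nodes. It remains to extract an assignment. Each valid variable is either frozen to a value, which we assign, or free. Consider a valid clause whose variables are all valid. Either it is satisfied by its frozen variables, or it is non-separating and has at least two edges to free variables.

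These non-separating clauses and their free variables form a forest. Indeed, the colors on their edges are finite trees, and at each such node an outgoing tree is strictly larger than the trees coming in along the other edges. This is impossible around a cycle (compare \cite[Lem.~2.7]{SSZ}). Root each component at a variable. Every clause in the forest has a child variable, so all of them can be satisfied greedily from the roots down. Only clauses which are invalid, or adjacent to an invalid variable, may be violated.
\end{proof}

Theorem~\ref{t:main}b is proved in Appendix~\ref{a:interp}.

\begin{proof}[Proof of Corollary~\ref{c:col}]
Under $\dot P$, let all colors equal one uniform element of $[q]$. Let $\hat P$ be uniform on pairs of distinct colors. Then $\Sigma(P)=\log q+(d/2)\log(1-1/q)$.

Let $Y$ count the proper colorings of the random $d$-regular multigraph with color classes of equal size. Under our hypothesis, \cite{KPW} shows that $\E Y=n^{O(1)}e^{n\Sigma(P)}$ and $\E Y^2=O((\E Y)^2)$ along multiples of $2q$. By strict concavity of entropy, those with profile farther than $\delta$ from $P$ make an exponentially small contribution to $\E Y$. So $P$ is tight, and Theorem~\ref{t:general} applies.
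\end{proof}

\section{Reduction to tree recursion by local updates}\label{s:alg}

In this section we prove Proposition~\ref{p:alg}. The classes are the variables and the clauses at each position $0,\dots,L-1$.

\subsection{Local update}

Ignore the edge types that wrap around the cycle. From each remaining type, select $\lfloor t_\star N/w\rfloor$ input edges in a uniformly random order. We process these edges in a fixed order of types. Given those already processed, the next one of type $(u,u')$ is a uniformly random pair among the half-edges of $u$ and $u'$ not yet used.

The algorithm maintains a colored graph $(a,H)$ on the nodes of the input, with the same marks. In each class it also maintains a bijection $\theta$ from the half-edges not yet used by processed edges to the free half-edges of $H$. Initially $H$ is empty, $\theta$ is the identity, and the colors are drawn from $P^\rho$ given the marks.

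For a half-edge $h$, let $B(h)$ be the set of nodes at distance less than $r$ in $H$ from the node of $h$. An input edge of type $(u,u')$ is processed as follows.
\begin{enumerate}[1.]
\item Let $e$ be its image under $\theta$. Draw a pair $e_*$ of the same type by the planted rule, and abort if this fails.
\item Let $B$ be the union of $B(h)$ over the endpoints $h$ of $e$ and $e_*$. For $f\in\{e,e_*\}$, let $Y(f)$ be the sum of $Q(a',H+f)$ over all $a'$ that agree with $a$ outside $B$.
\item With probability $\min\{1,Y(e)/Y(e_*)\}$, add $e$ to $H$. Otherwise add $e_*$, and call the step a \textbf{rejection}.
\item Resample the colors in $B$ from $Q$, conditional on the new graph and on the colors outside $B$.
\item Update $\theta$. In each of $u$ and $u'$, remove the half-edge just processed from the domain. If another element was mapped to the half-edge just added to $H$, redirect it to the unused endpoint of $e$.
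\end{enumerate}
The set $B$ has bounded size. We keep track of the counts $N_{u,c}$ and $F_{u,c}$, so by \eqref{e:Q} each step takes a bounded number of arithmetic operations.

\begin{lem}\label{l:exact}
After each step, $(a,H)$ has the planted law with the current edge counts.
\end{lem}

\begin{proof}
We argue by induction, viewing $Q$ as a sub-probability measure whose missing mass is the probability of aborting. After step 1, the configuration $(a,H+e_*)$ has law $Q$. Given this, $e$ is uniform among the $F_uF_{u'}$ pairs that are free in $H$.

Fix the marks, the graph $H$, the unordered pair $\{e,e_*\}$, and the colors outside $B$. This makes sense because $B$ is symmetric in $e$ and $e_*$. The two ways of assigning the roles of $e$ and $e_*$ have probabilities $Y(e_*)/(F_uF_{u'})$ and $Y(e)/(F_uF_{u'})$. Step 3 is the Metropolis exchange for these probabilities, so it preserves them. Step 4 then restores the conditional law of the colors in $B$.
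\end{proof}

\subsection{Number of rejections}

For a free half-edge $h$, let $\mu_h$ be the conditional law of $a_h$ under the weight $W_0(\cdot,H)$, given the colors outside $B(h)$. Its entries are bounded away from zero. For a free pair $f=(h,h')$, put $x(f)\equiv\langle\mu_h,\mu_{h'}\rangle$.

Suppose the current state is balanced. With probability $1-O(1/n)$, the four sets $B(h)$ in step 2 are disjoint and mutually non-adjacent. In that case (P2) gives $Y(e)/Y(e_*)=(1+o(1))\,x(e)/x(e_*)$. By (P1), the conditional probability of a rejection is therefore $p+o(1)$, where
\[
p\equiv\frac1{(F_uF_{u'})^2}\sum_{f,f_*}\psi(a_{f_*})\Big(1-\frac{x(f)}{x(f_*)}\Big)_+
\]
and the sum is over free pairs of type $(u,u')$.

To compute $\E p$, explore the planted configuration from four uniformly chosen free half-edges. In the limit their neighborhoods are independent trees. Each further half-edge of a node in class $u$ is matched into class $u'$ with probability $m_{uu'}/N$, independently of its color. Its partner then belongs to a node with law $P^\rho$, conditioned on the shared color.

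On such a tree, $\mu_h$ is the true conditional law of $a_h$. Its distribution is given by $r$ steps of \eqref{e:rec}, with the weights $t_\star/w$ replaced by the smaller numbers $m_{uu'}/N$ and the difference moved to $\bot$. By monotonicity it is dominated by the corresponding $\dot\xi^r_i$ or $\hat\xi^r_j$. The conditional mean of $\psi(a_{f_*})$ given the vectors $\mu_h$ is $x(f_*)$. So \eqref{e:pinsker} and \eqref{e:small} give
\[
\E p=\E\big(x(f_*)-x(f)\big)_++o(1)\le\E|x(f)-1|+o(1)\le\sqrt2\,\eta+o(1),
\]
uniformly over the steps.

\begin{proof}[Proof of Proposition~\ref{p:alg}]
Altering one node or edge affects the data $(a_h,\mu_h)$ of boundedly many free half-edges. So $np$ is a Lipschitz function of the configuration. By Lemmas~\ref{l:conc} and~\ref{l:exact} and a union bound, with high probability the conditional chance of rejection is at most $1.5\eta$ at every step. By the Azuma--Hoeffding inequality, with high probability at most $1.6\eta LN$ steps are rejections.

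Each rejection creates at most two new half-edges that are not fixed by $\theta$, and other steps create none. A processed input edge is added to $H$ unless its step is a rejection or one of its ends is not fixed by $\theta$. Hence all but $4.8\eta LN$ processed edges belong to the final graph $H$, and their halves have equal colors. The unprocessed edges form a fraction at most $2\eta+w/L+o(1)$. Finally, by Lemma~\ref{l:exact} the final node data are independent samples from $P^\rho$, up to an event of exponentially small probability. This gives the claim about the profile.
\end{proof}

\section{Solution of tree recursion}\label{s:sat}

In this section we prove Proposition~\ref{p:saturation}. The planted systems used here serve only to construct a barrier for \eqref{e:rec}. They are unrelated to the input of the algorithm.

A \textbf{scheme} is a finite collection of classes together with rates $\lambda_{uu'}$, whose sum at each class is at most $1-\rho$. The edge counts are independent Poisson variables with means $\lambda_{uu'}N$. We condition on their using at most $(1-\rho/2)N$ half-edges in each class, which fails with probability $e^{-\Omega(n)}$.

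We also \textbf{pin} some half-edges, meaning that their colors are revealed. In a designated set $A$ of classes, all half-edges are pinned. Elsewhere each is pinned independently with probability $s$. The observation $\cO$ consists of the marks, the edges and the pins. Define the relative entropy
\[
D\equiv\E\log\frac{\P(H\,|\,\text{marks, pins, edge counts})}{U(H)}\ge0.
\]
Pinning more half-edges increases $D$ by a conditional mutual information. Therefore
\begin{equation}\label{e:pins}
\text{each additional expected pin increases $D$ by at most $\log|\cA|$.}
\end{equation}

\subsection{Likelihood ratios}

We sometimes enlarge $\cO$ by \textbf{probes} of density $\delta$. These are specified by a class $u$ and a function $\ell:\cA\to[1/4,3/4]$. Each free half-edge $h$ in $u$ is selected independently with probability $\delta$, and then emits a Bernoulli bit with mean $\ell(a_h)$.

Let $\mathcal{L}(a)$ be the likelihood of the values of the pins and probes, given their locations. Define
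\[
W_*(a)\equiv\mathcal{L}(a)\frac{Q(a,H)}{U(H)},\qquad
W(a)\equiv\mathcal{L}(a)W_0(a,H)\exp\Big\{-\frac1{\min\pi}\sum_{u,c}|N_{u,c}-\pi(c)N|\Big\},
\]
and let $Z_*$ and $Z$ be their sums over $a$. The posterior law of the colors is $W_*/Z_*$. In the next two lemmas, $C$ denotes constants depending only on $P$.

\begin{lem}\label{l:lr}
We have $Z\le n^{O(1)}Z_*$ and $\E|\log Z_*-\log Z|=o(n)$. The function $\log Z$ is $C\log(1/\rho)$-Lipschitz. Moreover, the information $\iota\equiv-\log\P(a\,|\,\cO)$ of the true coloring satisfies $\E|\iota-\E\iota|=o(n)$. These estimates are uniform in the rates.
\end{lem}

\begin{proof}
We have $\dkl(\pi_u|\pi)\le\|\pi_u-\pi\|_1/\min\pi$. So \eqref{e:ratio} gives $W\le n^{O(1)}W_*$ everywhere, and $W_*=e^{o(n)}W$ on balanced colorings. With high probability the posterior gives mass at least $1/2$ to balanced colorings, and then $Z_*\le e^{o(n)}Z$. Both $\log Z$ and $\log Z_*$ are always $O(n)$. This proves the first assertion.

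Adding an edge $(h,h')$ multiplies $Z$ by at most a constant. For a lower bound, take any coloring of the smaller graph, and change $a_h$ and $a_{h'}$ to their true common color. This respects the pins and the other edges. It loses a factor at most $\rho^{-C}$ in weight, and it is at most $|\cA|^2$-to-one. Similarly, changing the data at an isolated node changes $Z$ by a factor at most $\rho^{-C}$. Two configurations at distance $j$ are connected by $O(j)$ such moves, which gives the Lipschitz bound.

Finally, $\iota=\log Z_*-\log W_*(a)$ is within $o(n)$ in $L^1$ of $\log Z-\log W(a)$. The latter is Lipschitz, so Lemma~\ref{l:conc} applies.
\end{proof}

The following is the only place where tightness is used. Let $D_1$ be the value of $D$ for one variable class and one clause class, with rate $1-\rho$ and no pins.

\begin{lem}\label{l:quiet}
If $P$ is tight and $\rho$ is small, then $D_1\le C\sqrt\rho\,\log(1/\rho)\,n$ for infinitely many $n$.
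\end{lem}

\begin{proof}
Here $Z_*$ is the density of the planted law of $(\text{marks},H)$ with respect to the \emph{null} law, in which $H$ is uniform. Under the null law we may take $H$ to be a random subgraph of $\G_n$, with an independent number of edges. This number is at least $(1-2\rho)N$ with high probability.

Let $\delta=\rho/\log(1/\rho)$, and consider a coloring counted by $Z_\delta(\G_n)$. We have $P^\rho\ge(1-\rho)^{\max\{d,k\}}P$, and the conditional probabilities under $P^\rho$ are at least $\rho^C$. Hence the node factors of this coloring contribute at least
\[
-n\big[\mathcal{H}_{\dot P}(\text{colors}\,|\,\text{marks})+\alpha\mathcal{H}_{\hat P}(\text{colors}\,|\,\text{marks})\big]-C\rho n
\]
to $\log W$. The edge factors and the penalty together contribute at least $nd\mathcal{H}(\pi)-C\rho n$. So $W\ge e^{-n\Sigma(P)-C\rho n}$.

By tightness, for infinitely many $n$ we therefore have $Z_*\ge e^{-C\rho n}$ with null probability at least $e^{-\delta n}/2$. By Markov's inequality, $Z_*>e^{2\delta n}$ has null probability at most $e^{-2\delta n}$. Thus the event
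\[
e^{-C\rho n}\le Z_*\le e^{2\delta n}
\]
has null probability at least $e^{-\delta n}/3$, and planted probability at least $e^{-C\rho n}$ after enlarging $C$.

On this event $\log Z\le2\delta n+O(\log n)$. Lemmas~\ref{l:conc} and~\ref{l:lr} then force the planted mean of $\log Z$ to be at most $C\sqrt\rho\log(1/\rho)n$. Since $D_1=\E\log Z_*+o(1)=\E\log Z+o(n)$, the lemma follows.
\end{proof}

\subsection{Concentration of posterior marginals}

From now on, $\mu_h$ denotes the posterior law of $a_h$ given $\cO$, and $\mu_{h_1\dots h_j}$ the joint posterior of several colors. Let $\emp_u$ be the empirical distribution of $\mu_h$ over the free half-edges of $u$. Let $\nu_u$ be its mean, which depends on $n$, $s$ and the rates.

\begin{lem}\label{l:reg}
Fix an interval $J\subset(0,1/2)$. The following hold after averaging over $s\in J$, uniformly in the rates.
\begin{enumerate}[a.]
\item If $h_1,\dots,h_j$ are independent uniformly chosen free half-edges from prescribed classes, then
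\[
\E\|\mu_{h_1\dots h_j}-\mu_{h_1}\otimes\dots\otimes\mu_{h_j}\|_1\to0.
\]
\item For every continuous $g$ and every class $u$, we have $\E|\int g\,d\emp_u-\int g\,d\nu_u|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) This is the pinning argument of \cite{Mon,CKPZ}. Write $X=(a_{h_1},\dots,a_{h_i})$. Then
\[
-\frac{d}{ds}\mathcal{H}(X\,|\,\cO)=\frac1{1-s}\sum_hI(X;a_h\,|\,\cO),
\]
where the sum is over all half-edges, and all quantities are conditional on $h_1,\dots,h_i$. The entropy is bounded, and each class has at least $\rho N/2$ free half-edges. So the integral of $I(X;a_{h_{i+1}}\,|\,\cO)$ over $J$ is $O(1/n)$. Sum over $i<j$ and apply Pinsker's inequality.

(b) The mean of $\emp_u$ is the posterior mean of $\pi_u^{\mathrm{fr}}$, which tends to $\pi$. This settles affine $g$. Next let $\mathsf{h}$ be the binary entropy function, and for $\ell:\cA\to[1/4,3/4]$ let
\[
g_\ell(\mu)\equiv\mathsf{h}\Big(\sum_c\mu(c)\ell(c)\Big)-\sum_c\mu(c)\mathsf{h}(\ell(c)).
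\]
This is the information that one probe gives about a color with law $\mu$. All derivatives of $\mathsf{h}$ of order at least two are nonzero at $1/3$. Differentiating in $\ell$ at the constant function $1/3$, we see that the $g_\ell$ and the affine functions span a space whose closure contains all polynomials. So it suffices to treat $g=g_\ell$.

Let $G(s)\equiv\int g_\ell\,d\nu_u\in[0,\log2]$. It is nonincreasing in $s$, because $g_\ell$ is concave. For a given value of $\cO$, let $f(\delta)$ be the conditional entropy of $a$ given this value and probes of density $\delta$ on $u$. Then $-f'(\delta)$ is the sum, over free $h$ in $u$, of the information in a probe at $h$ given the other probes. Probes are conditionally independent given $a$, so this sum is nonincreasing in $\delta$. Therefore
\begin{equation}\label{e:convex}
F_u\int g_\ell\,d\emp_u=-f'(0)\ge\frac{f(0)-f(\delta)}\delta\ge-f'(\delta).
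\end{equation}

Both $f(0)$ and $f(\delta)$ are conditional expectations, given $\cO$, of a variable $\iota$ as in Lemma~\ref{l:lr}. So for fixed $\delta$, the quotient in \eqref{e:convex} is within $o(n)$ of its mean in $L^1$. Probes of density $\delta$ can be simulated from additional pins of density $\delta$, and $F_u/\E F_u\to1$. Hence $-\E f'(\delta)\ge G(s+\delta)\,\E F_u-o(n)$.

It follows that $\int g_\ell\,d\emp_u\ge G(s+\delta)$, up to an error that vanishes in $L^1$. The left side has mean $G(s)$, so
\[
\E\Big|\int g_\ell\,d\emp_u-G(s)\Big|\le2\big[G(s)-G(s+\delta)\big]+o(1).
\]
The average of the right side over $J$ is $O(\delta/|J|)+o(1)$. Now let $\delta\downarrow0$.
\end{proof}

By the chain rule, one more edge of type $(u,u')$ increases $D$ by the expected relative entropy of its conditional law given $\cO$, with respect to a uniform free pair $(h,h')$. By (P1) this equals $\E\varphi\big(\E[\psi(a_h,a_{h'})\,|\,\cO]\big)+o(1)$. Differentiating the Poisson law and applying Lemma~\ref{l:reg} gives
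\begin{equation}\label{e:deriv}
\frac1N\frac{\partial D}{\partial\lambda_{uu'}}=K(\nu_u,\nu_{u'})+o(1).
\end{equation}
The error vanishes after averaging over $s\in J$, uniformly in the rates.

\subsection{Construction of a barrier}

We now fix the parameters. By Lemma~\ref{l:quiet}, we can choose $\rho\le\eta/2$ such that $D_1\le\eta^3N/24$ for infinitely many $n$. We restrict to these $n$. Choose $s_0\le\eta/2$ with $4s_0\log|\cA|\le\eta^3/24$, and let
\[
J\equiv[s_0,2s_0],\qquad w_0\equiv1/s_0.
\]
Given $w\ge w_0$, choose $M\ge2w$ with $2w\log|\cA|\le\eta^3M/24$.

Place one variable class and one clause class at each position of $\Z/M\Z$. In the \textbf{cyclic scheme} with parameter $t$, the variables at $i$ and the clauses at $i+p$ are joined at rate $t/w$ for each $0\le p<w$. Let $A$ consist of the classes at positions $0,\dots,w-1$. Write $\dot\nu_i$ and $\hat\nu_i$ for the laws $\nu_u$ of the two classes at position $i$.

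\begin{lem}\label{l:low}
Consider the cyclic scheme with $A$ pinned. Along a subsequence of $n$, there are parameters $t_n\to t\in[1-\eta,1-\rho]$ and $s_n\to s\in J$ with the following properties. The conclusions of Lemma~\ref{l:reg} hold at $(t_n,s_n)$ without averaging. All the laws $\dot\nu_i,\hat\nu_i$ converge in $\mathscr{P}$. Their limits, denoted by the same symbols, satisfy
\[
K(\dot\nu_{i_0},\hat\nu_{j_0})\le\eta^2/2\quad\text{for some }i_0,j_0.
\]
\end{lem}

\begin{proof}
First leave $A$ unpinned, so that all half-edges are pinned with probability $s$, and take $t=1-\rho$. For $\tau\in[0,1]$, give the type $(i,i+p)$ the rate
\[
\tau t/w+(1-\tau)\,t\,\mathbf{1}\{p=0\},\qquad0\le p<w.
\]
These schemes are invariant under rotation, so $\dot\nu_i$ and $\hat\nu_i$ do not depend on $i$. The total rate does not depend on $\tau$. By \eqref{e:deriv}, the average of $\partial D/\partial\tau$ over $s\in J$ is therefore $o(n)$.

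At $\tau=1$ we have the cyclic scheme. At $\tau=0$ we have $M$ independent uncoupled systems, for which \eqref{e:pins} gives $D\le M(D_1+4s_0N\log|\cA|)$. Pinning $A$ adds at most $2wN\log|\cA|$. Hence, for the cyclic scheme with $A$ pinned and $t=1-\rho$, the average of $D$ over $s\in J$ is at most $(\eta^3/8+o(1))MN$.

Now vary $t$ in $[1-\eta,1-\rho]$, an interval of length at least $\eta/2$. Since $D\ge0$, \eqref{e:deriv} shows that the average over $(t,s)$ of
\[
\bar K\equiv\frac1{Mw}\sum_{i\in\Z/M\Z}\sum_{p=0}^{w-1}K(\dot\nu_i,\hat\nu_{i+p})
\]
is at most $\eta^2/4+o(1)$. So $\bar K\le\eta^2/2$ on a fraction $1/2-o(1)$ of the parameters.

The conclusions of Lemma~\ref{l:reg} reduce to countably many errors, each tending to zero on average over $(t,s)$. By a diagonal argument we can choose $(t_n,s_n)$ with $\bar K\le\eta^2/2$ at which all these errors tend to zero. Pass to a subsequence by compactness.
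\end{proof}

\begin{lem}\label{l:cavity}
The limits in Lemma~\ref{l:low} equal $\top$ at positions $0,\dots,w-1$. At every position $i$ they satisfy
\begin{equation}\label{e:super}
\begin{aligned}
\dot\nu_i&\pg\dot\Gamma\Big(s\top+\frac{(1-s)t}w\sum_{p=0}^{w-1}\hat\nu_{i+p}+(1-s)(1-t)\bot\Big),\\
\hat\nu_i&\pg\hat\Gamma\Big(s\top+\frac{(1-s)t}w\sum_{p=0}^{w-1}\dot\nu_{i-p}+(1-s)(1-t)\bot\Big).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The claims for pinned classes are clear. Let $u\notin A$, and add one node $v$ to $u$ without changing the Poisson means. The enlarged system is within $o(1)$ in total variation of the following one.
\begin{quote}
Sample the original system. Give $v$ independent marks, colors and pins. Each half-edge of $v$ independently stays free with probability $1-t$, or selects each of the $w$ neighboring classes with probability $t/w$. In the latter case it is joined to a uniformly random free half-edge of its color in that class.
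\end{quote}
Indeed, in the enlarged system the numbers of edges of each type and color are independent Poisson variables with means of order $n$. Given these, the half-edges of $v$ are hit with the stated probabilities, up to $o(1)$. Removing the edges at $v$ shifts the Poisson variables by $O(1)$, which costs $o(1)$ in total variation. If two joint laws of colors and observations are close in total variation, then their posteriors are close in $L^1$. So we may compute with the description above.

Let $h_1,\dots,h_j$ be the half-edges joined to $v$, and let $h$ be a uniformly random free half-edge of $u$. As in (P1), given the colors, the $h_i$ have density $(1+o(1))\prod_i\psi(a_{v,i},a_{h_i})$ with respect to independent uniform choices. Here $a_{v,i}$ is the color of the half-edge of $v$ joined to $h_i$. This density is bounded. By Lemma~\ref{l:reg}a, we may thus replace the original posterior $\mu_{h_1\dots h_jh}$ by the product of its marginals, at a cost $o(1)$ in total variation. There are two consequences.

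First, the new observations change the posterior at $h$ by $o(1)$. So the mean law of the marginal at a free half-edge of $u$ tends to the same limit $\nu_u$ in the enlarged system.

Second, condition on the first half-edge of $v$ being free. By Lemma~\ref{l:reg}b, in the limit the other half-edges of $v$ are observed through independent experiments. Each is pinned with probability $s$. Otherwise it is observed through $\nu_{u'}$ with probability $t/w$ for each neighboring class $u'$, and through $\bot$ with probability $1-t$. The first half-edge may be pinned as well, which only adds information. So the limiting law of its posterior dominates the right side of \eqref{e:super}.

In the enlarged system the nodes of $u$ are exchangeable, as are the half-edges of each node, and $F_u$ is concentrated. Hence these two limiting laws coincide.
\end{proof}

\subsection{Sliding and conclusion}

\begin{proof}[Proof of Proposition~\ref{p:saturation}]
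Unroll the cycle: keep $\dot\nu_i,\hat\nu_i$ for $0\le i<M$, and set both equal to $\top$ for all other $i\in\Z$. Then \eqref{e:super} holds on all of $\Z$. For $w\le i<M$, the positions it involves lie in $[0,M+w)$, where the new sequence agrees with the periodic one. For all other $i$, its left side is $\top$.

The iterates \eqref{e:rec} decrease in $r$. By continuity they converge to a fixed point $(\dot\xi,\hat\xi)$ of the recursion. We claim that for every $z\in\Z$,
\begin{equation}\label{e:slide}
\dot\xi_i\pl\dot\nu_{i+z}\quad\text{and}\quad\hat\xi_i\pl\hat\nu_{i+z}\qquad\text{for all }i\in\Z.
\end{equation}
For $i\notin[0,L)$ this is trivial, since $\dot\xi_i=\hat\xi_i=\bot$. It therefore holds for all $z\le-L$, since then the right sides equal $\top$ for $i\in[0,L)$.

Suppose \eqref{e:slide} holds for $z$, and let $i\in[0,L)$. Then $\dot\xi_i=\dot\Gamma(\omega)$, where
\begin{align*}
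\omega&\pl\frac{t_\star}w\sum_{p=0}^{w-1}\hat\nu_{i+z+p}+(1-t_\star)\bot\\
&\pl\frac{t_\star}w\top+\frac{t_\star}w\sum_{p=0}^{w-1}\hat\nu_{i+z+1+p}+\Big(1-t_\star-\frac{t_\star}w\Big)\bot\\
&\pl s\top+\frac{(1-s)t}w\sum_{p=0}^{w-1}\hat\nu_{i+z+1+p}+(1-s)(1-t)\bot.
\end{align*}
In the second line we raised $\hat\nu_{i+z}$ to $\top$, and raised mass $t_\star/w$ of $\bot$ to $\hat\nu_{i+z+w}$. The third line raises further mass of $\bot$. It uses $t_\star/w\le s_0\le s$ and $t_\star=1-2\eta\le(1-s)t$, which also show that the coefficient of $\bot$ in the second line is nonnegative.

By monotonicity of $\dot\Gamma$ and \eqref{e:super}, we get $\dot\xi_i\pl\dot\nu_{i+z+1}$. The same argument, with the window $\{i-w+1,\dots,i\}$, gives $\hat\xi_i\pl\hat\nu_{i+z+1}$. This proves \eqref{e:slide} by induction.

In particular $\dot\xi_i\pl\dot\nu_{i_0}$ and $\hat\xi_j\pl\hat\nu_{j_0}$ for all $i,j$. By Lemma~\ref{l:low} and the monotonicity of $K$, we have $K(\dot\xi_i,\hat\xi_j)\le\eta^2/2$. Since $K$ is continuous, \eqref{e:small} holds for large $r$.
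\end{proof}

\appendix

\section{Interpolation bound}\label{a:interp}

We prove Theorem~\ref{t:main}b by the combinatorial interpolation of \cite{BGT}, which was applied to coupled Poisson models in \cite{HMU}. Let $V(\G)$ be the least number of clauses of $\G$ violated by an assignment. Altering one clause changes $V$ by at most one. So by the Azuma--Hoeffding inequality, $V$ is within $o(n)$ of its mean with high probability, in both ensembles.

\begin{lem}\label{l:interp}
For fixed $L\ge w\ge1$, we have $\E V(\G_{n,L,w})\ge\E V(\G_{nL})-o(n)$.
\end{lem}

\begin{proof}
Start with $n$ variables at each position of $\Z/L\Z$, and add $\lfloor\alpha nL-n^{2/3}\rfloor$ clauses. A \emph{local} clause chooses a uniform position $j$, and then $k$ independent uniform positions from $\{j-w+1,\dots,j\}$. A \emph{global} clause chooses $k$ independent uniform positions from the whole cycle. In both cases it takes a uniformly random unused half-edge at each chosen position, with an independent literal.

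For any mixture of the two kinds, every position retains $\Omega(n^{2/3})$ unused half-edges, except with probability $\exp\{-n^{\Omega(1)}\}$. On this event the order of the clauses is irrelevant. If all clauses are local, the matching is uniform given the numbers of clauses and edges of each type, and these numbers are within $o(n)$ of those in $\G_{n,L,w}$. So the two instances can be coupled to differ in $o(n)$ clauses. If all clauses are global, the same holds with $\G_{nL}$.

Change the clauses from local to global one at a time. Condition on the other clauses, and let $S$ be the set of their optimal assignments. The last clause increases $V$ exactly when every element of $S$ violates it. This happens exactly when its $k$ signed variables define the same function $f:S\to\{0,1\}$.

Let $q_i(f)$ be the probability that a random unused half-edge at position $i$, with a random literal, defines $f$. Up to errors $O(n^{-2/3})$, the probabilities of an increase for a local and for a global clause are the two sides of
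\[
\frac1L\sum_j\sum_f\Big(\frac1w\sum_{p=0}^{w-1}q_{j-p}(f)\Big)^k\ge\sum_f\Big(\frac1L\sum_iq_i(f)\Big)^k.
\]
The inequality is Jensen's. Summing over the $O(n)$ changes proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}b]
For $\alpha>\asat$, the upper bound of \cite{DSS} is a first moment estimate, and gives $\P(V(\G_n)=0)\le e^{-cn}$ for some $c>0$. An instance with $V\le xn$ becomes satisfiable after flipping at most $xn$ literals, one in each violated clause. Since the literals are uniform,
\[
\P(V(\G_n)\le xn)\le e^{-cn}\sum_{j\le xn}\binom{nd}j.
\]
This tends to zero for some $x>0$ depending only on $d$ and $k$. By Lemma~\ref{l:interp} and concentration, $V(\G_{n,L,w})\ge xnL/2$ with high probability.
\end{proof}

\end{document}
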